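\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bi}{\mathbf{i}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ev}{ev}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
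\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{vista}[thm]{Vista}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{\sc The size of the modular cohomology of finite general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G=GL_n\F_q$ with $q=p^r$. We show that the mod $p$ cohomology of $G$ in degrees at most $d$ has dimension $\binom{d+t}{t}$, where $t=r\lfloor n^2/4\rfloor$, up to a factor bounded by a fixed power of $|G|$. This holds for all $p$, $r$, $n$ and $d$. We also show that the number of independent modular characteristic classes of degree at most $d$ for representations over $\F_q$ grows exactly exponentially in $d$. The lower bounds come from a counting principle in Morava $E$-theory which applies to every finite group. It makes the lower bound in Quillen's dimension theorem effective, and it shows that a group with Sylow subgroup of order $p^a>1$ has nonzero mod $p$ cohomology in a positive degree less than $2a(p-1)$.
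\end{abstract}

\section{Introduction}

We estimate the size of $H^*(GL_n\F_q;\F_p)$, where $q=p^r$, uniformly in the rank and the degree. Quillen~\cite{QuillenK} computed the cohomology of $GL_n\F_q$ away from $p$, showed that at $p$ it is trivial in the limit $n\to\infty$, and left the unstable groups open. Much of the later work concerns the first degree in which they are nonzero. Bendel, Nakano and Pillen~\cite{BNP} found that degree for $p$ large compared to $n$. Lahtinen and Sprehn~\cite{LS} constructed nonzero classes in degrees linear in $n$ for every $q$. Galatius, Kupers and Randal-Williams~\cite{GKRW} proved vanishing below a line of slope $1$ (slope $2/3$ for $q=2$), and Wang~\cite{Wang} showed that the slope $2/3$ is optimal.

Far less is known about how much cohomology lies above this edge. For a finite group $G$, write
\[ \beta_G(d)=\sum_{i=0}^d\dim H^i(G;\F_p). \]
By Quillen's dimension theorem~\cite{QuillenSpec}, $\beta_G(d)$ eventually grows like $d^t$, where $t$ is the $p$-rank of $G$. The theorem does not say when this growth sets in, and for $GL_n\F_q$ the usual parameters, obtained from Chern classes or norms, have degrees at least exponential in $n$. The classes of~\cite{LS} reach low degrees, but they are indexed by $H^*(GL_2\F_q)$, so for each $n$ they span only $O(d^r)$ dimensions in degrees at most $d$. In the other direction, a central series of a Sylow subgroup bounds the cohomology by a polynomial ring on $r\binom n2$ variables, about twice the $p$-rank. The general bounds in terms of sectional rank \cite{GT,Symonds} do not improve on this here. Our first result determines $\beta_G$ up to a fixed power of the group order.

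\begin{thm}[see Theorems~\ref{general} and~\ref{upper}]\label{intro1}
Let $G=GL_n\F_{p^r}$ with $n\geq2$, and put $t=r\lfloor n^2/4\rfloor$. Then for every $d\geq0$,
\[ |G|^{-5}\binom{d+t}{t}\ \leq\ \beta_G(d)\ \leq\ |G|\binom{d+t}{t}. \]
\end{thm}
\noindent
In particular, for fixed $q$,
\[ \log\beta_{GL_n\F_q}(d)\sim\frac{rn^2}{4}\log\frac{d}{n^2} \]
whenever $n$ and $d/n^2$ both tend to infinity, however slowly. So the growth predicted by the Krull dimension is already under way in quadratic degrees.

A modular characteristic class of degree $i$ for representations over $\F_q$ is an element of $\prod_nH^i(GL_n\F_q;\F_p)$. For $i>0$ these form a finite-dimensional space, by the vanishing theorems. We find its order of growth.

\begin{thm}[see Theorem~\ref{exponential}]\label{intro2}
There are constants $0<c<C$, depending only on $q$, such that for all large $d$,
\[ e^{cd}\ \leq\ \sum_{i=1}^d\sum_{n\geq1}\dim H^i(GL_n\F_q;\F_p)\ \leq\ e^{Cd}. \]
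\end{thm}

Below the quadratic range the lower bound of Theorem~\ref{intro1} is empty. There we prove:

\begin{thm}[see Corollary~\ref{lowcor}]\label{intro3}
There are constants $c,C>0$, depending only on $q$, such that
\[ \beta_{GL_n\F_q}(d)\geq e^{c(d/n)^2}\qquad\text{for } Cn\leq d\leq n^2. \]
Moreover, for fixed $j\geq2$, the number $\beta_{GL_n\F_q}(4rjn)$ is at least a positive constant times $n^{r\lfloor j^2/4\rfloor}$.
\end{thm}
\noindent
Thus any given power of $n$ is exceeded by the number of classes in some range of degrees linear in $n$.

The method behind the lower bounds is not special to linear groups.

\begin{thm}[see Theorem~\ref{general}]\label{intro4}
Let $G$ be any finite group, with Sylow $p$-subgroup of order $p^a>1$ and $p$-rank $t$. Then
\[ \beta_G(d)\geq|G|^{-5}\binom{d+t}{t} \]
for all $d$, and $H^d(G;\F_p)\neq0$ for some $d$ with $0<d<2a(p-1)$.
\end{thm}

Our starting point is the construction of~\cite{LS}, which takes a transfer along the finite set of linear embeddings of a small vector space into a representation. We take such transfers in Morava $E$-theory. There they can be evaluated by counting fixed points, using the characters of Hopkins, Kuhn and Ravenel~\cite{HKR}. A class of high skeletal filtration has highly divisible character values. Hence counts which separate many representations with little divisibility force many cohomology classes of low degree. At height one this belongs to the circle of ideas of Atiyah~\cite{Atiyah}, although we know no reference for the last assertion of Theorem~\ref{intro4}. The two upper bounds are proved by separate algebraic arguments.

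Our results count classes without exhibiting them, and we do not show that the classes are non-nilpotent. The lower bounds concern $\beta_G(d)$ rather than a single degree. For $d=o(n^2)$ our upper and lower bounds for an individual group do not match; see Vista~\ref{vista}.

Section~\ref{fixedpoints} sets up the classes in $E$-theory, and section~\ref{counting} proves the counting principle. We apply it to arbitrary finite groups in section~\ref{finitegroups} and to $GL_n\F_q$ in section~\ref{lowdegrees}. Sections~\ref{unitriangular} and~\ref{relations} prove the upper bound of Theorem~\ref{intro1}. Section~\ref{schur} bounds certain Ext groups of polynomial functors, and section~\ref{number} uses these bounds to prove Theorem~\ref{intro2}.

\subsection*{Conventions}

We fix a prime $p$ and write $q=p^r$ and $k=\overline{\F}_p$. Cohomology of a finite group has coefficients in $\F_p$ when none are shown. The dimension of a graded vector space means its total dimension, and $\N$ contains $0$.

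\section{Fixed-point classes}\label{fixedpoints}

Fix $h\geq1$ and put $A=(\Z/p)^h$. Let $E$ be the Morava $E$-theory of a formal group of height $h$ over $\F_p$, so that
\[ E^*=\Z_p[[u_1,\dots,u_{h-1}]][u^{\pm1}],\qquad |u|=2. \]
If $x_1,\dots,x_h\in E^0(BA)$ are the Euler classes of the standard characters of $A$, then
\[ E^*(BA)=E^*[[x_1,\dots,x_h]]/([p](x_1),\dots,[p](x_h)), \]
and this is a finite free $E^*$-module \cite[\S5]{HKR}. Consequently, for any finite group $G$,
\begin{equation}\label{kunneth}
E^0(BG\times BA)=E^0(BG)\otimes_{E^0}E^0(BA).
\end{equation}

In order to count generators we want a principal coefficient ring, so we pass to $K=E/(u_1,\dots,u_{h-1})$. This is an associative ring spectrum with a ring map $E\to K$ \cite[\S\S3--4]{Strickland}. We have $K^*=\Z_p[u^{\pm1}]$, and by freeness
\[ K^0(BA)=\Z_p[[x_1,\dots,x_h]]/([p](x_1),\dots,[p](x_h)). \]

Over $\Z_p$, the series $[p](x)/x$ is a unit times an Eisenstein polynomial of degree $p^h-1$. Let $\cO$ be the ring of integers of its splitting field, a discrete valuation ring. The roots of this polynomial, together with $0$, form a group isomorphic to $(\Z/p)^h$ under formal addition. Choose a basis $\pi_1,\dots,\pi_h$ of this group and put $\pi=\pi_1$. Then $\pi_i\cO=\pi\cO$ for all $i$, and $\pi^{p^h-1}\cO=p\cO$. Define a homomorphism of $\Z_p$-algebras
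\[ \chi\colon K^0(BA)\longrightarrow\cO,\qquad x_i\longmapsto\pi_i. \]
We also write $\chi$ for its composite with $E^0(BA)\to K^0(BA)$. It is a specialization of the character map of~\cite{HKR}. Since the $\pi_i$ form a basis, $\chi$ is nonzero on the Euler class of every nontrivial character of $A$.

\begin{defn}
For a finite group $\Gamma$ and a finite $\Gamma$-set $X$, let $[X]\in E^0(B\Gamma)$ be the transfer of $1$ along the covering $E\Gamma\times_\Gamma X\to B\Gamma$.
\end{defn}

The class $[X]$ is additive in $X$ and natural for group homomorphisms. The next lemma is a special case of the transfer formula of~\cite{HKR}.

\begin{lemma}\label{marks}
For a finite $A$-set $X$ we have $\chi[X]=|X^A|$.
\end{lemma}
\begin{proof}
It suffices to show that $\chi[A/B]=0$ for a proper subgroup $B$. Let $e$ be the Euler class of a nontrivial character of $A$ which is trivial on $B$. The projection formula gives $e\cdot[A/B]=0$, and $\chi(e)\neq0$.
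\end{proof}

Write $F^sK^0(Y)$ for the kernel of restriction to the $(s-1)$-skeleton of a CW complex $Y$. This filtration is natural and multiplicative.

\begin{lemma}\label{divisible}
If $z\in F^{2m}K^0(BA)$, then $\chi(z)\in\pi^m\cO$.
\end{lemma}
\begin{proof}
Let $I=(x_1,\dots,x_h)$, so that $\chi(I)\subset\pi\cO$. We compare the skeletal and $I$-adic filtrations as in~\cite{Atiyah}. By the Atiyah--Hirzebruch spectral sequence, $\bigoplus_sF^s/F^{s+1}$ is a subquotient of $H^{\mathrm{even}}(A;\Z_p)$, with $x_i$ acting as the first Chern class of the $i$-th character. Since $H^*(A;\Z_p)$ is a finitely generated module over the polynomial ring on these Chern classes, so is the subquotient. If it is generated in degrees at most $2c$, then
\[ F^{2m}\subset I^{m-c}+F^s\qquad\text{for all $m\geq c$ and all $s$.} \]
The $K$-groups of the finite skeleta are finitely generated $\Z_p$-modules, so their $\lim^1$ vanishes and $\bigcap_sF^s=0$. As $K^0(BA)$ is compact and its submodules are closed, it follows that $F^{2m}\subset I^{m-c}$.

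Now let $z\in F^{2m}$ with $m>0$. For all large $N$ we have $z^N\in F^{2mN}\subset I^{mN-c}$, so $\chi(z)^N\in\pi^{mN-c}\cO$. Divide valuations by $N$ and let $N\to\infty$.
\end{proof}

\section{The counting principle}\label{counting}

Let $G$ be a finite group and $T$ a set of homomorphisms $A\to G$. For a finite $(G\times A)$-set $X$ and $\rho\in T$, let $X^\rho$ be the set of points fixed by $(\rho(g),g)$ for all $g\in A$.

\begin{defn}
A function $T\to\mathbb{Q}$ is \emph{admissible} if it is a $\Z_{(p)}$-linear combination of functions of the form $\rho\mapsto|X^\rho|$.
\end{defn}

Write $\mathbf 1_\rho$ for the indicator function of $\rho\in T$.

\begin{prop}\label{principle}
Suppose $p^v\mathbf 1_\rho$ is admissible for every $\rho\in T$, and put $m=v(p^h-1)$. Then
\[ |T|\ \leq\ 1+\sum_{i=1}^m\dim H^{2i-1}(G)\ \leq\ \beta_G(2m). \]
\end{prop}
\begin{proof}
Consider the $\cO$-linear map
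\[ \ev\colon\cO\otimes_{\Z_p}K^0(BG)\longrightarrow\cO^T,\qquad 1\otimes c\longmapsto\bigl(\chi(\rho^*c)\bigr)_{\rho\in T}, \]
and let $\Lambda$ be its image. Given a finite $(G\times A)$-set $X$, write $[X]=\sum_jc_j\times z_j$ using~\eqref{kunneth}. Pulling back along $(\rho,\mathrm{id})\colon A\to G\times A$ and applying Lemma~\ref{marks} gives
\[ |X^\rho|=\sum_j\chi(\rho^*c_j)\,\chi(z_j). \]
So $\Lambda$ contains every admissible function. Hence it contains $p^v\cO^T=\pi^m\cO^T$.

By Lemma~\ref{divisible}, $\ev$ carries $F^{2m+2}K^0(BG)$ into $\pi^{m+1}\cO^T$. Thus $\Lambda/\pi^{m+1}\cO^T$ is a quotient of $\cO\otimes_{\Z_p}(K^0(BG)/F^{2m+2})$. The group $K^0(BG)/F^{2m+2}$ has a filtration whose quotients are subquotients of $H^{2i}(G;\Z_p)$ for $0\leq i\leq m$. For $i>0$ the group $H^{2i}(G;\Z_p)$ is finite, and the Bockstein maps $H^{2i-1}(G)$ onto its subgroup of elements killed by $p$. Therefore $\Lambda/\pi^{m+1}\cO^T$ can be generated by $1+\sum_{i=1}^m\dim H^{2i-1}(G)$ elements. Since $\cO$ is principal, so can its submodule $(\pi^m\cO/\pi^{m+1}\cO)^T$, which needs $|T|$ generators.
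\end{proof}

\begin{remark}
For $G=\Z/p$ and $T=\Hom(A,G)$ one may take $v=1$, and the first inequality is an equality for every $h$.

For a second example take $h=1$, $G=GL_n\F_q$ and $X=\F_q^n$, with $n\geq2$. Let $T$ consist of the trivial representation and one with $\lceil n/p\rceil$ Jordan blocks. The two fixed-point counts are $q^n$ and $q^{\lceil n/p\rceil}$, and constants are admissible, so we may take $v=r\lceil n/p\rceil$. We obtain a nonzero class in a positive degree less than $2r(p-1)\lceil n/p\rceil$. When $r=1$ and $n$ is a power of $p$, the largest such degree is exactly that of the nonzero class in \cite[Theorem~1]{LS}.
\end{remark}

\section{Arbitrary finite groups}\label{finitegroups}

For a general group we take $X$ to be the group itself.

\begin{thm}\label{general}
Let $G$ be a finite group with Sylow $p$-subgroup of order $p^a>1$.
\begin{enumerate}[(i)]
\item For every $h\geq1$, the number of conjugacy classes of homomorphisms $(\Z/p)^h\to G$ is at most $\beta_G(2a(p^h-1))$.
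\item $H^d(G)\neq0$ for some odd $d<2a(p-1)$.
\item If $G$ contains $(\Z/p)^t$, then $\beta_G(d)\geq|G|^{-5}\binom{d+t}{t}$ for all $d\geq0$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $T$ be a set of representatives for the conjugacy classes. For $\sigma\in T$, let $G\times A$ act on $X=G$ by $(g,g')\cdot x=gx\sigma(g')^{-1}$. Then $X^\rho$ is the set of elements conjugating $\sigma$ to $\rho$, so the associated function is $|C_G(\sigma(A))|\,\mathbf 1_\sigma$. Hence $p^a\mathbf 1_\sigma$ is admissible, and Proposition~\ref{principle} gives (i). For $h=1$ we have $|T|\geq2$, and the proposition gives (ii).

For (iii), let $h\geq0$ be maximal with $2a(p^h-1)\leq d$. There are at least $p^{ht}$ homomorphisms $(\Z/p)^h\to G$, so $\beta_G(d)\geq p^{ht}/|G|$. This follows from (i) if $h\geq1$ and is trivial if $h=0$. Since $t\leq a$, the maximality of $h$ gives $d+t\leq2ap^{h+1}$. Using $a^t/t!\leq e^a$ and $2e<p^3$, we find
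\[ \binom{d+t}{t}\leq\frac{(2ap^{h+1})^t}{t!}\leq p^{ht}(2ep)^a\leq p^{ht}|G|^4.\qedhere \]
\end{proof}

\begin{remark}
The bound in (ii) is close to the best possible: $GL_2\F_{p^a}$ has no cohomology in degrees $0<d<a(2p-3)$ \cite{QuillenK,FP}.

The estimate in (iii) cannot be reversed for general groups, even with a different power of $|G|$. For the extraspecial group $2^{1+2m}_+$, which has rank $t=m+1$, Quillen's computation~\cite{QuillenExtra} shows that $\beta_G(d)/\binom{d+t}{t}$ tends to $2^{-m}\prod_{i=0}^{m-1}(2^i+1)$.
\end{remark}

The matrices $\left[\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right]$ with diagonal blocks of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$ form an elementary abelian subgroup of $GL_n\F_q$ of rank $r\lfloor n^2/4\rfloor$. So (iii) proves the lower bound of Theorem~\ref{intro1}.

\section{Classes in low degrees}\label{lowdegrees}

To reach degrees below $n^2$ we need smaller values of $v$. We obtain them by varying only a $j$-dimensional summand of the representation. The passage from homomorphisms to embeddings in the proof is Lov\'asz's argument~\cite{Lovasz}.

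\begin{thm}\label{low}
For $2\leq j\leq n$ and $h\geq1$,
\[ \beta_{GL_n\F_q}\bigl(2rjn+2rj^2p^h\bigr)\ \geq\ q^{h\lfloor j^2/4\rfloor-j^2}. \]
\end{thm}
\begin{proof}
Put $b=\lceil(n-j)/p^h\rceil$, and choose a submodule $W_0\subset(\F_qA)^b$ of dimension $n-j$. This is possible because all composition factors are trivial. Let $T$ consist of the representations $W\oplus W_0$, where $W$ runs over the isomorphism classes of $j$-dimensional $\F_qA$-modules. Counting homomorphisms into the block subgroup of $GL_j\F_q$ described above shows that $|T|\geq q^{h\lfloor j^2/4\rfloor-j^2}$. We regard functions on $T$ as functions of $W$.

Let $N$ be an $\F_qA$-module of dimension at most $j$, and take $X=\Hom_{\F_q}(N,\F_q^n)$. The associated admissible function is
\[ W\longmapsto|\Hom_A(N,W_0)|\cdot|\Hom_A(N,W)|. \]
The first factor does not depend on $W$. It divides $q^{jb}$, since $\Hom_A(N,(\F_qA)^b)$ has dimension $b\dim N$. Hence $q^{jb}|\Hom_A(N,-)|$ is admissible. Sorting homomorphisms by their kernels gives
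\[ |\Hom_A(N,W)|=\sum_{N'\subset N}|\Emb_A(N/N',W)|, \]
where $\Emb_A$ denotes the set of injective module maps. By induction on $\dim N$, the function $q^{jb}|\Emb_A(N,-)|$ is admissible as well. For $\dim N=j$ it equals $q^{jb}|\Aut_A(N)|\,\mathbf 1_N$, and the $p$-part of $|\Aut_A(N)|$ divides $q^{\binom j2}$.

So Proposition~\ref{principle} applies with $v=r\bigl(jb+\binom j2\bigr)$. Since $bp^h\leq n+p^h$,
\[ 2v(p^h-1)\leq2rjn+rj(j+1)p^h\leq2rjn+2rj^2p^h.\qedhere \]
\end{proof}

\begin{cor}\label{lowcor}
Let $2\leq j\leq n$.
\begin{enumerate}[(i)]
\item $\beta_{GL_n\F_q}(4rp^9jn)\geq q^{j^2}$.
\item $\beta_{GL_n\F_q}(4rjn)\geq q^{-j^2}\bigl(n/(pj)\bigr)^{r\lfloor j^2/4\rfloor}$.
\end{enumerate}
\end{cor}
\begin{proof}
For (i), take $h=9$ and note that $9\lfloor j^2/4\rfloor\geq2j^2$. Part (ii) is trivial for $n<pj$. Otherwise take $h=\lfloor\log_p(n/j)\rfloor$.
\end{proof}

Theorem~\ref{intro3} follows, taking $j=\lfloor d/(4rp^9n)\rfloor$ in (i) for its first assertion.

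\section{The unitriangular group}\label{unitriangular}

We turn to the upper bound of Theorem~\ref{intro1}. In this section we bound $H^*(GL_n\F_q)$ by the cohomology of a free differential module over a polynomial ring. The passage from a finite group of Lie type to a restricted Lie algebra is familiar from \cite{FP,LN}.

Put $a=\lfloor n/2\rfloor$ and $b=\lceil n/2\rceil$. The unitriangular group $U$ is a Sylow $p$-subgroup of $GL_n\F_q$, and
\[ U=M\rtimes L,\qquad M=\Mat_{a,b}\F_q,\qquad L=1+\fl. \]
Here $M$ is the upper right block, and $\fl$ consists of the strictly upper triangular matrices supported in the two diagonal blocks. We regard $M$ and $\fl$ as $\F_p$-vector spaces, of dimensions $t=rab$ and $l$, so that $|U|=p^{t+l}$. Let $M^\vee=\Hom(M,\F_p)$, and let $S=\bigoplus_jS^j$ be the symmetric algebra on $M^\vee$. The restricted Lie algebra $\fl$ acts on $M$ by commutators and on $S$ by derivations. Let $u(\fl)$ be its restricted enveloping algebra.

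\begin{lemma}\label{degenerate}
We have
\[ \beta_{GL_n\F_q}(d)\ \leq\ \beta_U(d)\ \leq\ 2^t\sum_{i+j\leq d}\dim\Ext^i_{u(\fl)}(\F_p,S^j). \]
\end{lemma}
\begin{proof}
Restriction to $U$ is injective. As an $L$-module, $H^*(M)$ is $S$ if $p=2$ and $\Lambda(M^\vee)\otimes S$ if $p$ is odd, and in both cases $S^j$ lies in degree at least $j$. The module $\Lambda(M^\vee)$ has $2^t$ composition factors, all trivial. So the Hochschild--Serre spectral sequence gives $\beta_U(d)\leq2^t\sum_{i+j\leq d}\dim H^i(L;S^j)$.

Grade matrices by their distance from the diagonal, which we call height, and give $M^\vee$ and $S$ the induced gradings. The subgroups $1+\fl_{\geq c}$ form the lower central series of $L$. Since $(1+e)^p=1+e^p$, they also form its Jennings series. By~\cite{QuillenGr}, the associated graded ring of $\F_pL$ with respect to the augmentation ideal is therefore $u(\fl)$. If $e\in\fl$ is homogeneous of height $c$, then $1+e$ acts on $S$ as the identity, plus the derivation $e$, plus terms raising height by more than $c$. So height makes $S^j$ a filtered $\F_pL$-module whose associated graded is the $u(\fl)$-module $S^j$. Lifting a graded free resolution of $\F_p$ to a filtered one yields a spectral sequence from $\Ext^*_{u(\fl)}(\F_p,S^j)$ to $H^*(L;S^j)$.
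\end{proof}

Choose a basis $e_1,\dots,e_l$ of $\fl$, and let $\cU$ be the ordinary enveloping algebra. The elements $z_i=e_i^p-e_i^{[p]}$ are central, $\cU$ is free over $\F_p[z_1,\dots,z_l]$, and $u(\fl)=\cU/(z_1,\dots,z_l)$. Let $P=\cU\otimes\Lambda(\fl)$ be the Chevalley--Eilenberg resolution of $\F_p$, with differential $\delta_0$. Let $y_1,\dots,y_l$ be variables of cohomological degree $2$.

The next lemma is May's resolution~\cite{May}, in the form given by the Shamash--Eisenbud construction \cite[\S7]{Eisenbud}. We include the proof because $\cU$ is not commutative.

\begin{lemma}\label{shamash}
There is an operator $\delta=\sum_{\bi\in\N^l}y^{\bi}\delta_{\bi}$, where $\delta_{\bi}$ is a $\cU$-linear endomorphism of $P$ of homological degree $2|\bi|-1$, such that
\[ \delta^2=\sum_iy_iz_i. \]
For any $u(\fl)$-module $N$, precomposition with $\delta$ is a differential on
\[ \cC(N)=\Hom_{\cU}(P,N)[y_1,\dots,y_l], \]
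and its cohomology is $\Ext^*_{u(\fl)}(\F_p,N)$.
\end{lemma}
\begin{proof}
We construct $\delta_{\bi}$ by induction on $|\bi|$. The coefficient of $y^{\bi}$ in the required identity says that $\delta_0\delta_{\bi}+\delta_{\bi}\delta_0$ equals a map of degree $2|\bi|-2$ determined by the earlier choices. The earlier identities make this a chain map. For $|\bi|=1$ it is some $z_i$, which is zero on $H_0(P)$, and otherwise it has positive degree. In both cases it is null-homotopic, so $\delta_{\bi}$ exists.

Let $D$ be the graded dual of $\F_p[y]$. It suffices to show that the complex $X=((P/zP)\otimes D,\delta)$ of free $u(\fl)$-modules resolves $\F_p$. Take exterior variables $\eta_i$ of homological degree $1$, and equip $X'=P\otimes\Lambda(\eta)\otimes D$ with the operator
\[ \delta+\sum_i\Bigl(z_i\frac{\partial}{\partial\eta_i}-y_i\eta_i\Bigr), \]
using the usual sign rule. Its square is zero. There are chain maps
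\[ X\longleftarrow X'\longrightarrow\Bigl(\Lambda(\eta)\otimes D,\,-\sum y_i\eta_i\Bigr). \]
The first kills the $z_i$ and $\eta_i$, and the second is induced by the augmentation of $P$. Filter all three complexes by the degree in $D$. On associated graded complexes the first map is a quasi-isomorphism because $z_1,\dots,z_l$ is a regular sequence on $P$, and the second is one because $P$ resolves $\F_p$. The complex on the right is dual to the Koszul resolution of $\F_p$ over $\F_p[y]$, so its homology is $\F_p$ in degree $0$.
\end{proof}

Let $\xi_1,\dots,\xi_t$ be a basis of $M^\vee$ and put
\[ R=\F_p[y_1,\dots,y_l,\xi_1^p,\dots,\xi_t^p]. \]
Derivations are linear over $p$-th powers, so the differential $\partial$ of
\[ \cC=\cC(S)=\Lambda(\fl^\vee)\otimes S[y_1,\dots,y_l] \]
is $R$-linear. As an $R$-module, $\cC$ is free of rank $2^lp^t$. We regrade $\cC$ by placing the $i$-cochains with values in $S^j$ in degree $i+2\lfloor j/p\rfloor$. Then $\partial$ has degree $1$ and every variable of $R$ has degree $2$. Since $2\lfloor j/p\rfloor\leq j$, Lemmas~\ref{degenerate} and~\ref{shamash} give
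\begin{equation}\label{reduction}
\beta_{GL_n\F_q}(d)\leq2^t\sum_{i\leq d}\dim H^i(\cC).
\end{equation}

\section{Commutator relations}\label{relations}

The ring $R$ has $l+t$ variables, and we must cut these down to $t$. For $\xi\in M^\vee$, consider the quadric
\[ f_\xi=\sum_iy_i\,(e_i\xi)^p\in R. \]

\begin{lemma}\label{homotopy}
Multiplication by $f_\xi$ on $\cC$ is null-homotopic by an $R$-linear homotopy.
\end{lemma}
\begin{proof}
We differentiate the identity $\delta^2=\sum y_iz_i$, as one does for matrix factorizations. Let $e\in\fl$ act on $S'=S[\epsilon]/(\epsilon^2)$ by
\[ e+\epsilon\phi_e,\qquad\text{where }\phi_e=\xi^{p-1}e(\xi)\in S. \]
This is a Lie algebra action, because $e(\phi_{e'})-e'(\phi_e)=\phi_{[e,e']}$. In characteristic $p$ we have $\sum_ie^i\phi e^{p-1-i}=(\operatorname{ad}e)^{p-1}\phi$, and so $(e+\epsilon\phi_e)^p=e^p+\epsilon\,e^{p-1}(\phi_e)$. Hochschild's identity~\cite{Hochschild} states that
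\[ e^{p-1}\bigl(\xi^{p-1}e(\xi)\bigr)=\xi^{p-1}e^p(\xi)-e(\xi)^p. \]
(To see this, expand $e^p(\xi^p)$ by the Leibniz rule over $\Z$ and divide by $p$.) Hence $z_i$ acts on $S'$ as $-\epsilon(e_i\xi)^p$.

Now $\Hom_{\cU}(P,S')[y]=\cC[\epsilon]/(\epsilon^2)$, and precomposition with $\delta$ has the form $\partial+\epsilon\sigma$ with $\sigma$ an $R$-linear map. Its square is the action of $\sum y_iz_i$, which is $-\epsilon f_\xi$. Therefore $\partial\sigma+\sigma\partial=-f_\xi$.
\end{proof}

\begin{lemma}\label{dimension}
The common zero set of the $f_\xi$ in $k^{l+t}$ has dimension at most $t$.
\end{lemma}
\begin{proof}
Regard the $y_i$ as the coordinates of a point $e\in\fl\otimes k$, and the $\xi_j^p$ as the coordinates of a point $v\in M\otimes k$. The structure constants lie in $\F_p$, so $f_\xi(e,v)=-\xi([e,v])$. Since $\F_q\otimes_{\F_p}k=k^r$, the zero set is $Y^r$, where
\[ Y=\{(e',e'',v)\mid e'v=ve''\}. \]
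Here $v\in\Mat_{a,b}k$, and $e',e''$ are strictly upper triangular matrices over $k$ of sizes $a$ and $b$.

The product of the two upper triangular Borel subgroups has finitely many orbits on $\Mat_{a,b}k$, represented by the partial permutation matrices. Let $v$ be such a matrix, of rank $j$, and let $Y_v$ be the fibre of $Y$ over $v$. The stabilizer of $v$ contains the unipotent group $1+Y_v$ and a torus of dimension $a+b-j$. So the orbit of $v$ has dimension at most $\binom a2+\binom b2+j-\dim Y_v$. As $j\leq a$ and $b\in\{a,a+1\}$, we obtain
\[ \dim Y\leq\binom a2+\binom b2+a=ab.\qedhere \]
\end{proof}

\begin{thm}\label{upper}
For all $n\geq2$ and $d\geq0$,
\[ \beta_{GL_n\F_q}(d)\ \leq\ q^{n(n-1)}\binom{\lfloor d/2\rfloor+t}{t}\ \leq\ |GL_n\F_q|\binom{d+t}{t}. \]
\end{thm}
\begin{proof}
Extend scalars to $k$. By Lemma~\ref{dimension}, the quadrics $f_\xi$ generate an ideal of height at least $l$. So we may choose linear combinations $f_1,\dots,f_l$ of them, and then linear forms $w_1,\dots,w_t$ in the variables of $R$, which together form a system of parameters. This is a regular sequence in any order, and $R/(f,w)$ has dimension $2^l$.

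Put $\bar\cC=\cC/(w)\cC$. The complex $\bar\cC/(f)\bar\cC$ has dimension $2^l\cdot2^lp^t$, and it is quasi-isomorphic to the Koszul complex of $f_1,\dots,f_l$ on $\bar\cC$. By Lemma~\ref{homotopy}, the cone of each $f_i$ on $\bar\cC$ is $R$-linearly isomorphic to a sum of two shifts of $\bar\cC$. So the Koszul complex is a sum of $2^l$ shifts of $\bar\cC$. It follows that
\[ \dim H^*(\bar\cC)\leq2^lp^t. \]

If $w$ has degree $2$ and acts injectively on a complex $\cC'$, the long exact sequence gives $\dim H^i(\cC')\leq\dim H^{i-2}(\cC')+\dim H^i(\cC'/w\cC')$. Apply this to $w_1,\dots,w_t$ in turn. All complexes involved lie in non-negative degrees, so we get
\[ \sum_{i\leq d}\dim H^i(\cC)\leq2^lp^t\binom{\lfloor d/2\rfloor+t}{t}. \]
Now use~\eqref{reduction} and $2^{t+l}p^t\leq|U|^2=q^{n(n-1)}\leq|GL_n\F_q|$.
\end{proof}

This completes the proof of Theorem~\ref{intro1}.

\begin{remark}
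The proofs show that both bounds of Theorem~\ref{intro1}, with the same constants, hold for every subgroup of $GL_n\F_q$ containing $U$. This covers $SL_n\F_q$, the parabolic subgroups, and $U$ itself.
\end{remark}

\section{Schur functors}\label{schur}

When $n$ is comparable to $d$, counting monomials in the matrix entries only bounds $\dim H^d(GL_n\F_q)$ by $d^{O(d)}$. To do better we use the fact that a partition of $m$ is covered by about $\sqrt m$ rows and $\sqrt m$ columns. This lets us count monomials in $O(m)$ variables, whatever the value of $n$. From now on $C$ denotes an absolute constant, which may increase from line to line.

We say that an object of a derived category is \emph{built from $N$} members of some class if it is an iterated extension of at most $N$ shifts of such members. Exact functors preserve this relation. Let $\cP$ be the category of strict polynomial functors over $k$, with its duality $F^\sharp(V)=F(V^*)^*$. Write $\nabla_\lambda$ for the Schur functors, with $\nabla_{(m)}=S^m$, and put $\Delta_\lambda=\nabla_\lambda^\sharp$. For a dominant weight $\lambda$ of the algebraic group $GL_N$, write $\nabla(\lambda)$ and $\Delta(\lambda)$ for the induced and Weyl modules. For a tuple $\ba$, put $S^{\ba}=\bigotimes_iS^{a_i}$, and similarly for other graded functors.

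We use the following standard facts. For the first four see \cite{FS} and \cite[II.4, II.A]{Jantzen}, and for the last see \cite{Chalupnik} and \cite[\S3]{Touze}.
\begin{enumerate}[(P1)]
\item If $F$ has degree $m$, then $\RHom_{\cP}(F,S^m(V\otimes-))=F^\sharp(V)$.
\item If $\lambda$ has at most $N$ rows, then $\RHom_{\cP}(\Delta_\lambda,F)=\RHom_{GL_N}(\Delta(\lambda),F(k^N))$.
\item For a block upper triangular parabolic subgroup with Levi factor $L$ and unipotent radical $U'$, Kempf's vanishing theorem gives
\[ \RHom_{GL_N}(\Delta(\lambda),Z)=\RHom_L(\Delta_L(\lambda),R\Gamma(U',Z)). \]
In particular, $\Ext^*(\Delta(\lambda),Z)=0$ unless $Z$ has a weight $\geq\lambda$.
\item $\Ext^*(\Delta_\lambda,\nabla_\mu)$ is $k$ if $\lambda=\mu$ and zero otherwise. Every $F$ is built from Schur functors, with $\nabla_\lambda$ used $\dim\Ext^*(\Delta_\lambda,F)$ times. The same holds for finite-dimensional rational $GL_N$-modules.
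\item Ringel duality is an exact functor on $D^b(\cP)$ which takes $S^{\ba}$ to $\Lambda^{\ba}$ and $\nabla_\lambda$ to $\Delta_{\lambda'}$, where $\lambda'$ is the conjugate partition.
\end{enumerate}

An \emph{exponential functor} is a sum $B=\bigoplus_aB^a$, with $B^a\in\cP$ of degree $a$, such that $B(V\oplus W)\cong B(V)\otimes B(W)$ naturally. Call it \emph{small} if $\dim B^a(k)\leq2^a$ for all $a$. The symmetric, exterior and divided power algebras $S,\Lambda,\Gamma$ are small, and so are their Frobenius twists. Another example is the rational cohomology
\[ \cH(W)=H^*(W^*,k) \]
of the vector group $W^*$, graded by polynomial degree. It is small because it is computed by the reduced cobar complex of $S(W)$.

\begin{lemma}\label{expext}
Let $X$ be a tensor product of at most $s$ divided or exterior powers, and $Y$ a tensor product of at most $s$ homogeneous components of small exponential functors. If both have degree $m$, then $\dim\Ext^*_{\cP}(X,Y)\leq8^m2^{s^2}$.
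\end{lemma}
\begin{proof}
Let $X_i$ and $Y_j$ be the exponential functors to which the factors belong. By the sum--diagonal adjunction \cite[\S1]{FFSS}, $\Ext^*(X,Y)$ is a direct sum of groups
\[ \bigotimes_{i,j}\Ext^*(X_i^{m_{ij}},Y_j^{m_{ij}}), \]
one for each matrix $(m_{ij})$ over $\N$ with the prescribed row and column sums. There are at most $2^{m+s^2}$ such matrices. So it suffices to bound each tensor factor by $4^{m_{ij}}$.

Let $B$ be small. For a composition $\mathbf c$ of $a$, the functor $\Gamma^{\mathbf c}$ is projective, and $\Hom(\Gamma^{\mathbf c},B^a)=\bigotimes_iB^{c_i}(k)$ has dimension at most $2^a$. This settles the case of $\Gamma^a$. By Koszul duality, $\Lambda^a$ has a resolution in which each $\Gamma^{\mathbf c}$ occurs once. There are at most $2^a$ compositions, so $\dim\Ext^*(\Lambda^a,B^a)\leq4^a$.
\end{proof}

Let $U_s$ be the algebraic group of unitriangular $s\times s$ matrices and $T_s$ the diagonal torus. The weights of $H^*(U_s,k)$ have the form $-\gamma$, with $\gamma$ a sum of simple roots. The number of these simple roots is the \emph{height} of $\gamma$.

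\begin{lemma}\label{unipotent}
If $\gamma$ has height at most $s^3$, then $\dim H^*(U_s,k)_{-\gamma}\leq e^{8s^2}$.
\end{lemma}
\begin{proof}
Put $f(z)=\sum_a\dim\cH^a(k)\,z^a$. The cohomology ring of $\mathbb G_a$ is generated by at most two classes in each weight $p^i$ \cite[I.4.27]{Jantzen}. So $f(z)\leq\prod_{i\geq0}(1-z^{2^i})^{-2}$ for $0<z<1$, and hence
\[ \sum_{c\geq1}\log f(e^{-c/s})\leq s\int_0^\infty\log f(e^{-x})\,dx\leq4\zeta(2)\,s<7s. \]
The group $U_s$ has a $T_s$-stable central series whose quotients are the root subgroups, and at most $s$ roots have any given height. By the Hochschild--Serre spectral sequences, the dimension in question is at most $z^{-s^3}\prod_{c\geq1}f(z^c)^s$ for every $0<z<1$. Take $z=e^{-1/s}$.
\end{proof}

\begin{prop}\label{hook}
Let $\lambda$ be a partition of $m\leq s^2$. Then $\nabla_\lambda$ is built from $C^{s^2}$ functors $S^{\ba}\otimes\Lambda^{\bb}$ with $\ba,\bb\in\N^s$. Dually, $\Delta_\lambda$ is built from $C^{s^2}$ functors $\Gamma^{\ba}\otimes\Lambda^{\bb}$.
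\end{prop}
\begin{proof}
All constructions below are natural in $V$. Suppose first that $\lambda$ has at most $s$ rows. By (P1)--(P3),
\[ \nabla_\lambda(V)=R\Gamma\bigl(U_s,S^m(V\otimes k^s)\bigr)_\lambda. \]
Filtering the coefficients by $T_s$-weights gives the pieces $S^{\ba}(V)\otimes H^*(U_s,k)_{-\gamma}$, where $\gamma=\ba-\lambda$. Each simple root occurs in $\gamma$ at most $m$ times, so Lemma~\ref{unipotent} applies. There are at most $2^{m+s}$ tuples $\ba$. Thus $\nabla_\lambda$ is built from $C^{s^2}$ functors $S^{\ba}$. By (P5) we conclude:
\begin{itemize}
\item[$(*)$] If $\tau$ has at most $s$ columns and $|\tau|\leq s^2$, then $\Delta_\tau$ is built from $C^{s^2}$ functors $\Lambda^{\bb}$ with $\bb\in\N^s$.
\end{itemize}

In general, let $\alpha$ consist of the first $s$ rows of $\lambda$, and $\tau$ of the remaining rows. Since $m\leq s^2$, the partition $\tau$ has at most $s$ columns. Let $W$ have dimension $m$. Apply (P3) to the parabolic subgroup of $GL(k^s\oplus W)$ with Levi factor $T_s\times GL(W)$ and unipotent radical $U'=\Hom(W,k^s)\rtimes U_s$. This gives
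\[ \nabla_\lambda(V)=\RHom_{GL(W)}\Bigl(\Delta_\tau(W),\,R\Gamma\bigl(U',S^m(V\otimes(k^s\oplus W))\bigr)_\alpha\Bigr). \]
The coefficients have a filtration with quotients $S^{\ba}(V)\otimes S^{m-|\ba|}(V\otimes W)$, on which $U'$ acts trivially. The cohomology of $\Hom(W,k^s)$ is $\bigoplus_{\be\in\N^s}\cH^{\be}(W)$, where $\cH^{\be}(W)$ has $T_s$-weight $-\be$. Filter by cohomological degree and by $T_s$-weight, and then take cohomology of $U_s$. We obtain a finite filtration of $\nabla_\lambda(V)$ whose associated graded is, up to shifts of summands,
\[ \bigoplus_{\ba,\be}S^{\ba}(V)\otimes H^*(U_s,k)_{-\gamma}\otimes\RHom_{\cP}\bigl(\Delta_\tau,\ \cH^{\be}\otimes S^{m-|\ba|}(V\otimes-)\bigr), \]
with $\gamma=\ba-\be-\alpha$. Here $|\be|\leq|\ba|\leq m$, so there are at most $4^{m+s}$ terms, and Lemma~\ref{unipotent} again bounds the middle factor.

By $(*)$, we may replace $\Delta_\tau$ by $\Lambda^{\bb}$ at the cost of a further factor $C^{s^2}$. The sum--diagonal adjunction and (P1) then turn the last factor into
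\[ \bigoplus_{\bb'+\bb''=\bb}\Ext^*_{\cP}(\Lambda^{\bb'},\cH^{\be})\otimes\Lambda^{\bb''}(V). \]
This sum has at most $2^{m+s}$ terms, and Lemma~\ref{expext} bounds the Ext groups by $C^{s^2}$.
\end{proof}

\begin{cor}\label{extbound}
Let $Y$ be a tensor product of two functors, each of the form $\nabla_\mu$, $\Delta_\mu$ or $\nabla_\mu^{(r)}$, where $(r)$ denotes the $r$-th Frobenius twist. If $Y$ has degree $m$, then
\[ \sum_\lambda\dim\Ext^*_{\cP}(\Delta_\lambda,Y)\leq C^m. \]
In particular, $Y$ is built from $C^m$ Schur functors.
\end{cor}
\begin{proof}
Apply Proposition~\ref{hook}, with $s=\lceil\sqrt m\rceil$, to $\Delta_\lambda$ and to both factors of $Y$, using that the Frobenius twist is exact. Then apply Lemma~\ref{expext} with $4s$ in place of $s$. There are at most $2^m$ partitions $\lambda$ of $m$. The last assertion is (P4).
\end{proof}

\section{The number of characteristic classes}\label{number}

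Let $\bG=GL(V)$ be the algebraic group, with $V=k^n$. We use the inequality of Bendel, Nakano and Pillen \cite[\S\S2.3--2.6, 6.15]{BNP}:
\begin{equation}\label{bnp}
\dim H^d(GL_n\F_q)\ \leq\ \sum_\lambda\dim H^d\bigl(\bG,\nabla(\lambda)\otimes\nabla(\lambda^*)^{(r)}\bigr).
\end{equation}
Here $\lambda$ runs over the dominant weights and $\lambda^*=(-\lambda_n,\dots,-\lambda_1)$. The inequality holds for every $p$. It follows from Lang's theorem and the good filtration of $k[\bG]$. The action of the centre shows that only weights with $\sum\lambda_i=0$ contribute. For such a weight, let $\lambda^+$ and $\lambda^-$ be the partitions formed by the positive entries of $\lambda$ and of $\lambda^*$. They have the same size.

\begin{lemma}\label{weights}
If the term of~\eqref{bnp} indexed by $\lambda$ is nonzero, then $|\lambda^+|\leq d$.
\end{lemma}
\begin{proof}
The term is the dimension of $\Ext^d_{\bG}(\Delta(\lambda)^{(r)},\nabla(\lambda))$. Apply the Hochschild--Serre spectral sequence for the Frobenius kernel $\bG_r$, and then (P3). We find $j\leq d$ and $\mu\geq\lambda$ such that $q\mu$ is a weight of $H^j(\bG_r,\nabla(\lambda))$.

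Write $\|\cdot\|$ for the $\ell^1$-norm. By \cite[I.9.13--14]{Jantzen}, $H^*(\bG_r,\nabla(\lambda))$ is, as a module for the torus, a subquotient of $\nabla(\lambda)\otimes B$ for a graded algebra $B$ generated in degrees $1$ and $2$. Its generators have weights $p^i\alpha$, with $\alpha$ a root or zero, where $i<r$ in degree $1$ and $i\leq r$ in degree $2$. So the weights of $B$ in degree $j$ have norm at most $qj$, and $q\|\mu\|\leq\|\lambda\|+qd$.

The partial sums of $\mu$ are at least those of $\lambda$, and both total sums are zero. Hence $\|\mu\|\geq2|\lambda^+|=\|\lambda\|$. It follows that $\|\lambda\|\leq qd/(q-1)\leq2d$.
\end{proof}

\begin{lemma}\label{mixed}
If $|\lambda^+|=|\lambda^-|=m$, then $\nabla(\lambda)$ is built from $C^m$ modules $\nabla_\mu(V)\otimes\nabla_\nu(V^*)$, where $\mu$ and $\nu$ are partitions of size at most $m$.
\end{lemma}
\begin{proof}
We may assume $m>0$. Let $a$ be the number of rows of $\lambda^+$ and put $b=n-a$. Let $\Gr$ be the Grassmannian of $a$-dimensional quotients of $V$, with tautological sequence $0\to\cS\to V\to\cQ\to0$. By Kempf's theorem,
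\[ \nabla(\lambda)=R\Gamma\bigl(\Gr,\nabla_{\lambda^+}(\cQ)\otimes\nabla_{\lambda^-}(\cS^*)\bigr). \]
As in~\cite{Kapranov}, resolve the diagonal of $\Gr\times\Gr$ by the equivariant Koszul complex with terms $\Lambda^i(\cQ\boxtimes\cS^*)^*$. By the Cauchy formula \cite[III.2]{ABW}, $\Lambda(\cQ\boxtimes\cS^*)$ has a filtration with quotients $\nabla_\kappa(\cQ)\boxtimes\Delta_{\kappa'}(\cS^*)$, one for each partition $\kappa$ with at most $a$ rows and $b$ columns. So $\nabla(\lambda)$ is built from the complexes
\[ R\Gamma\bigl(\Gr,\nabla_{\lambda^+}(\cQ)\otimes\nabla_\kappa(\cQ)^*\bigr)\otimes R\Gamma\bigl(\Gr,\nabla_{\lambda^-}(\cS^*)\otimes\Delta_{\kappa'}(\cS^*)^*\bigr), \]
each used once.

Consider the first factor. All weights of the $GL_a$-module $\nabla(\lambda^+)\otimes\nabla(\kappa)^*$ have entries at least $-b$. By (P3) and (P4), it is built from modules $\nabla(\mu)$ with $\mu_a\geq-b$. The bundle associated to $\nabla(\mu)$ has the cohomology of a line bundle on the variety of flags of quotients of dimensions $1,\dots,a$. Forgetting the last quotient makes this variety a $\mathbb P^b$-bundle, and the line bundle has degree $\mu_a$ on the fibres. So the cohomology vanishes if $-b\leq\mu_a<0$. Otherwise $\mu$ is a partition and the cohomology is $\nabla_\mu(V)$. By duality and (P2), the number of times it occurs is
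\[ \dim\Ext^*_{GL_a}\bigl(\Delta(\mu)\otimes\nabla(\kappa),\nabla(\lambda^+)\bigr)=\dim\Ext^*_{\cP}(\Delta_{\lambda^+},\nabla_\mu\otimes\Delta_\kappa). \]
This is zero unless $|\mu|+|\kappa|=m$, and it is at most $C^m$ by Corollary~\ref{extbound}.

The same argument applies to the second factor, since $\cS^*$ is the tautological $b$-dimensional quotient of $V^*$ and $\kappa'$ has at most $a$ columns. That factor is built from modules $\nabla_\nu(V^*)$, with multiplicities $\dim\Ext^*_{\cP}(\Delta_{\lambda^-},\nabla_\nu\otimes\nabla_{\kappa'})\leq C^m$. At most $C^m$ triples $(\kappa,\mu,\nu)$ contribute.
\end{proof}

\begin{thm}\label{exponential}
There is an absolute constant $C$ such that, for all $d\geq1$,
\[ \sum_{n\geq1}\dim H^d(GL_n\F_q)\leq C^{qd}. \]
On the other hand, if $n=\lfloor(d/(4rp^9))^{1/2}\rfloor$ is at least $2$, then $\beta_{GL_n\F_q}(d)\geq q^{n^2}$.
\end{thm}
\begin{proof}
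The second assertion is Corollary~\ref{lowcor}(i) with $j=n$. For the first, $H^d(GL_n\F_q)$ vanishes for $n>3d$ by \cite[Corollary~C]{GKRW}, so it suffices to bound each term.

By Lemma~\ref{weights}, at most $C^d$ weights $\lambda$ contribute to~\eqref{bnp}. For each of them, Lemma~\ref{mixed} shows that $\nabla(\lambda)\otimes\nabla(\lambda^*)^{(r)}$ is built from $C^d$ modules
\[ \bigl(\nabla_{\mu}\otimes\nabla_{\tilde\mu}^{(r)}\bigr)(V)\otimes\bigl(\nabla_{\nu}\otimes\nabla_{\tilde\nu}^{(r)}\bigr)(V^*), \]
in which all four partitions have size at most $d$. The two functors here have degree at most $(q+1)d$. By Corollary~\ref{extbound}, each such module is built from $C^{qd}$ modules $\nabla_\sigma(V)\otimes\nabla_\tau(V^*)$. Finally,
\[ H^*\bigl(\bG,\nabla_\sigma(V)\otimes\nabla_\tau(V^*)\bigr)=\Ext^*_{\bG}(\Delta_\tau(V),\nabla_\sigma(V)) \]
has dimension at most $1$ by (P4).
\end{proof}

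Theorem~\ref{intro2} follows by summing over degrees.

\begin{vista}\label{vista}
Fix $q$ and $\varepsilon>0$. For large $n$ and $d\geq\varepsilon n^2$, Theorems~\ref{intro1} and~\ref{intro3} show that $\log\beta_{GL_n\F_q}(d)$ has order $n^2\log(1+d/n^2)$. Between the linear and the quadratic range we have only placed it between constant multiples of $(d/n)^2$ and $d$. The upper bound ignores all cancellation between the terms of~\eqref{bnp}, and the lower bound sees only classes which survive to the theory $K$. We do not know the true order of growth in this range.
\end{vista}

\end{document}
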